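# A Market That Reaches Bayesian Consensus on Many Propositions with Polynomial Communication

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct a price adjustment process for a market in $d$ uncertain propositions. Its $n$ traders may have different priors, private information, and concave utilities, and they learn from everything the process shows them. After each trader has exchanged $O(d^5\log^5(2nd/\varepsilon))$ bits with an auctioneer, the market stops at a rational expectations equilibrium up to error $\varepsilon$, with balance holding in each state on average over the auctioneer's coins. If the traders share a prior, the process brings their posterior probabilities for all $d$ propositions into agreement with the prices. Earlier general bounds for agreement grow polynomially in $1/\varepsilon$ rather than in $\log(1/\varepsilon)$. With three or more traders the auctioneer can be removed. The main tool is a way to question a Bayesian agent adaptively while leaving her expectation of any one chosen random vector exactly unchanged.

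## 1 MOTIVATIONS

Pennock and Wellman (1996) built an economy whose equilibrium prices are the probabilities of a given Bayesian network. They offered it as a first step on three larger problems: aggregating beliefs, reasoning from distributed information, and allocating risk. In each, the hope is that prices can coordinate agents with little communication. We ask whether this hope is justified when the agents hold private information and draw inferences from the market itself.

### 1.1 RECONCILING BELIEFS

Bayesians with a common prior cannot agree to disagree (Aumann 1976), and by repeatedly announcing their expectations they eventually agree (Geanakoplos and Polemarchakis 1982). Aaronson (2005) made this quantitative. Two agents can agree on one expectation to within $\varepsilon$, with probability $1-\delta$, using $O(1/(\delta\varepsilon^2))$ bits. He proved a bound with the same dependence on $\varepsilon$ for many agents, gave a lower bound of order $\log(1/\varepsilon)$, and asked whether the upper bound can be improved. For $d$ expectations, Collina et al. (2024) obtain $O(d/(\delta\varepsilon^2))$ messages.

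These bounds are exponential in the number of digits of agreement. Having several propositions adds a further difficulty. They cannot be settled one at a time, because what is learned in settling one can reopen the others.

### 1.2 INFERENCE FROM DISPERSED EVIDENCE

A consensus need not equal the posterior given everyone's evidence. Conditions under which it does, exactly or approximately, are given by Feigenbaum et al. (2005), Ostrovsky (2012), Kong and Schoenebeck (2023), and Frongillo, Neyman, and Waggoner (2023). Under such conditions, a fast route to consensus is also a fast route to distributed inference.

### 1.3 ALLOCATING RISK WHEN PRICES CARRY INFORMATION

In a *rational expectations equilibrium*, each trader's demand is optimal given her own information and what prices reveal. Exact equilibria may fail to exist (Kreps 1977), though existence can be recovered generically (Radner 1979) or with noise (Anderson and Sonnenschein 1982). A process that searches for an equilibrium faces an additional problem, since its trial prices are informative too (Jordan 1982). A demand reported early in the search may no longer be wanted at its end.

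## 2 OVERVIEW

We give a single market mechanism for all three problems. Its communication is polynomial in the number of securities and the number of digits of accuracy, and does not depend on the size of the state space.

The main result is Theorem 5. In every finite securities economy, the mechanism ends with positions that are nearly optimal given *everything* the traders have observed, and that nearly balance on average in every state. Under a common prior this yields consensus (Theorem 6). For three or more agents no auctioneer is needed (Theorem 7). This reduces the dependence on $\varepsilon$ in Section 1.1 to polylogarithmic, for any number of propositions at once.

The construction starts from a cutting-plane search for prices. The search ends with a lottery over its own trial prices, under which the auctioneer nearly breaks even. A fixed-point argument supplies demands that would be optimal if traders could forget all rounds after the one the lottery selects. They cannot forget. Nor can those rounds be hidden completely, since a perfectly private query to a single party costs as much as her whole table of answers (Chor et al. 1998). However, the optimality of a position depends on only $d$ expectations, and we show how to run the later rounds without moving them.

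Section 3 fixes the model, and Section 4 develops the two components. Section 5 assembles the market and proves its properties. Section 6 applies it to Bayesian networks, and Section 7 discusses what remains open.

## 3 ECONOMIC SETTING

### 3.1 SECURITIES AND TRADERS

Let $\Omega$ be a finite set of states. There are $d$ *securities*, with payoff vector $f:\Omega\to K$, where $K\subseteq[0,1]^d$ is compact and convex. A proposition is a security that pays 0 or 1. Prices will lie in $K$. If $K$ is the convex hull of $f(\Omega)$, every price vector is therefore consistent with some probability distribution.

A *position* is a vector $w\in Q=[-1,1]^d$. Bought at prices $p$, it yields the sum of money $w\cdot(f(\omega)-p)$ in state $\omega$. Each trader $i=1,\ldots,n$ has

- a prior $P_i$ with full support on $\Omega$;
- a private *signal* $x_i$, which is a function of $\omega$;
- a utility $U_i(\omega,m)$, concave and continuously differentiable in money $m$.

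The dependence of $U_i$ on $\omega$ allows for risky endowments. We assume that utilities are scaled so that the derivative in $m$ satisfies $0\le U_i'\le1$ for $|m|\le d$. The signals may be correlated in any way.

### 3.2 MECHANISMS

In a *mechanism*, an auctioneer exchanges messages with each trader over a private channel. The auctioneer tosses private coins and does not observe $\omega$. The *view* $V_i$ of trader $i$ consists of her signal and all messages she has received. Her own messages are prescribed functions of her view, and may depend on the description of the economy.

At the end there is a price vector $p\in K$, known to all, and a position $w_i$ determined by $V_i$. We write $E_i$ for expectation over $\omega\sim P_i$ and the coins. The *regret* of trader $i$ is

$$r_i=\max_v\;E_i\Big[U_i\big(\omega,\,v(V_i)\cdot(f-p)\big)-U_i\big(\omega,\,w_i\cdot(f-p)\big)\Big],\tag{1}$$

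where $v$ ranges over all maps from final views to $Q$. Zero regret means that her position is optimal at the final prices, given all she has seen. Like the agents of Pennock and Wellman, our traders are competitive: they do not try to manipulate prices.

## 4 BUILDING BLOCKS

### 4.1 THE PRICE RULE

The auctioneer chooses trial prices by the center-of-gravity method. Set $K_1=K$. In round $s$, the trial price $c_s$ is the centroid of $K_s$. After learning an aggregate demand $Z_s\in[-n,n]^d$, the auctioneer sets

$$K_{s+1}=\{y\in K_s: Z_s\cdot(y-c_s)\ge0\}.$$

Volumes and centroids are taken in the affine hull of $K$.

The following fact is known. It is an *accuracy certificate* in the sense of Nemirovski, Onn, and Rothblum (2010); see also the expected variational inequalities of Zhang et al. (2025). We include the short proof.

**Theorem 1** *Let $0<\eta<1$ and $L\ge3d\ln(nd/\eta)$. For any $Z_1,\ldots,Z_L$ there are weights $\lambda_s\ge0$, summing to one, such that*

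$$\sum_{s=1}^L\lambda_s\,Z_s\cdot(y-c_s)\le\eta\qquad\text{for all }y\in K.\tag{2}$$

**Proof.** If some $Z_s\cdot(y-c_s)$ vanishes on all of $K$, put all the weight on that round.

Otherwise we use the theorem of Grünbaum (1960): a hyperplane through the centroid of a convex body leaves at least a fraction $1/e$ of the volume on each side. With $\alpha=\eta/(nd)$, it gives

$$\frac{\operatorname{vol}K_{L+1}}{\operatorname{vol}K}\le(1-1/e)^L<e^{-L/3}\le\alpha^d.$$

Suppose some $y\in K$ had $Z_s\cdot(y-c_s)>\eta$ for every $s$. For $y'\in K$ we have $|Z_s\cdot(y'-y)|\le nd$, so $y+\alpha(y'-y)\in K_{L+1}$. Then $K_{L+1}$ contains a copy of $K$ scaled by $\alpha$, which contradicts the volume bound.

Hence $\max_{y\in K}\min_s Z_s\cdot(y-c_s)\le\eta$, and the minimax theorem supplies the weights. □

Thus an auctioneer who fills the round-$s$ demand at the round-$s$ prices with probability $\lambda_s$ loses at most $\eta$ on average, whatever the securities pay.

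### 4.2 THE MASKING PROCEDURE

Suppose the auctioneer learns random bits $\beta_1,\ldots,\beta_M$ one at a time, and wants to ask a trader questions that depend on the bits so far. We let the trader keep a short list of candidate strings, one of which is true. She answers each question for every candidate, and the auctioneer uses only the relevant answer.

Each new bit doubles the list, so the list must be pruned, and pruning tells her something. The next theorem shows that it need not change her expectation of a chosen vector.

**Theorem 2** *Let $\beta_1,\ldots,\beta_M$ be bits and $g$ a vector in $\mathbb R^d$, jointly distributed on a finite probability space. There is a procedure in which, for each bit, the trader sends a table and the auctioneer replies with a random label in $\{1,\ldots,2d+2\}$, such that after each step $j$:*

*(a) the labels so far determine a list of at most $d+1$ strings, the list contains $\beta_1\cdots\beta_j$, and the auctioneer knows the place of that string in the list;*

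*(b) the conditional expectation of $g$ given the labels so far equals $E[g]$.*

*A table has $(2d+2)^2$ entries, each a probability and a place in a list. The auctioneer need not know the distribution.*

**Proof.** Write $\beta_{\le j}=\beta_1\cdots\beta_j$. For a string $\sigma$ of length $j$ and positive probability, let $\bar g(\sigma)=E[g\mid\beta_{\le j}=\sigma]$.

Label $j$ will be drawn with fresh coins, from a distribution that depends only on $\beta_{\le j}$ and the earlier labels. Consequently,

$$\text{given }\beta_{\le j},\text{ the first }j\text{ labels are independent of }(g,\beta_{j+1},\ldots,\beta_M).\tag{3}$$

Let $\mu$ be the conditional distribution of $\beta_{\le j}$ given the first $j$ labels. The list is the support of $\mu$. We maintain that it has at most $d+1$ elements and that

$$\sum_\sigma\mu(\sigma)\,\bar g(\sigma)=E[g].\tag{4}$$

By (3), the left side is the conditional expectation of $g$ given the labels, so (4) implies (b). Both conditions hold for $j=0$, when the list contains only the empty string.

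For the next step, define

$$\mu^+(\sigma b)=\mu(\sigma)\Pr(\beta_{j+1}=b\mid\beta_{\le j}=\sigma),\qquad b\in\{0,1\}.$$

By (3), this is the distribution of $\beta_{\le j+1}$ given the first $j$ labels. Its support $S$ has at most $2d+2$ elements. By the tower property, $\mu^+$ belongs to the polytope

$$D=\Big\{\nu\in\mathbb R_+^S:\ \sum_\tau\nu(\tau)=1,\ \ \sum_\tau\nu(\tau)\,\bar g(\tau)=E[g]\Big\}.$$

Since $D$ is defined by $d+1$ equations in nonnegative variables, each vertex has at most $d+1$ nonzero coordinates. Since $\dim D\le2d+1$, Carathéodory's theorem expresses $\mu^+$ as a convex combination of vertices,

$$\mu^+=\sum_{k=1}^{2d+2}\pi_k\nu_k.$$

The trader's table has a row for each $\tau=\sigma b\in S$, indexed by the place of $\sigma$ and the bit $b$. Entry $k$ of that row contains the probability $\pi_k\nu_k(\tau)/\mu^+(\tau)$ and, if this is positive, the place of $\tau$ in the support of $\nu_k$. Unused entries are arbitrary.

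The auctioneer looks up the row of the true string and draws $k$ with the stated probabilities. It reports $k$ and records the new place privately. Given the earlier labels, the pair $(\tau,k)$ then has probability $\pi_k\nu_k(\tau)$. So the new conditional distribution is $\nu_k$, which has support of size at most $d+1$ and satisfies (4). □

For instance, take two fair bits, with $g=3$ if both are 1 and $g=-1$ otherwise. After one bit the list is $\{0,1\}$. After two it is one of $\{00,11\}$, $\{01,11\}$, $\{10,11\}$, chosen uniformly when the truth is $11$. In each case the trader gives $11$ probability $1/4$, and her expectation remains zero.

Pruning a discrete measure while preserving chosen moments is called *recombination* in numerical integration (Litterer and Lyons 2012). Realizing a convex decomposition by a random signal is the splitting lemma of Aumann and Maschler (1995). Theorem 2 combines these ideas to protect an interactive computation.

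## 5 THE MARKET

Fix $0<\varepsilon<1$, and let $B=\lceil\log_2(2nd/\varepsilon)\rceil$. We want a mechanism with three properties.

**Property 1 (Rational expectations)** *The regrets satisfy $\sum_i r_i\le\varepsilon$.*

**Property 2 (Balance)** *For every state $\omega$ and every $y\in K$,*

$$E\Big[\sum_i w_i\cdot(y-p)\ \Big|\ \omega\Big]\le\varepsilon,$$

*where the expectation is over the auctioneer's coins.*

**Property 3 (Fast convergence)** *Each trader sends and receives $O(d^5B^5)$ bits, with an absolute constant.*

With $y=f(\omega)$, Property 2 says that in no state do the traders together take more than $\varepsilon$ from the market on average. Only the auctioneer's own lottery is averaged out, so the condition does not refer to anyone's prior.

After defining the search, we proceed in three stages. Stage one chooses the demands. Stage two builds a trading session that closes with probability $1/L$. These two stages allow real-valued messages. Stage three repeats the session and rounds the messages.

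### 5.1 THE SEARCH

Let $\eta=\varepsilon/4$. Let $L$ be the least power of two that is at least $3d\ln(nd/\eta)$, and $\gamma$ the greatest power of two that is at most $\varepsilon/(4d)$.

A *history* is a sequence $H=(Z_1,\ldots,Z_L)$ of vectors in $[-n,n]^d$ whose coordinates are multiples of $\gamma$. Write $H_s=(Z_1,\ldots,Z_{s-1})$ for the part before round $s$. The price rule makes the trial price a function $c(H_s)$. For each of the finitely many histories, fix weights $\lambda_s(H)$ satisfying (2).

A *demand schedule* for trader $i$ assigns a position $w_i(x,h)\in Q$ to each signal value $x$ and each partial history $h$ of length less than $L$. Given schedules, the *search* generates a history as follows. In round $s$ the auctioneer forms

$$W_s=\sum_i w_i(x_i,H_s).$$

It obtains $Z_s$ by rounding each coordinate of $W_s$ to an adjacent multiple of $\gamma$, independently and without bias.

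Rounding changes a coordinate by at most $\gamma$. So by (2), for any schedules and on every run,

$$\sum_s\lambda_s(H)\,W_s\cdot\big(y-c(H_s)\big)\le\eta+d\gamma\le\varepsilon/2\qquad\text{for all }y\in K.\tag{5}$$

### 5.2 STAGE ONE: THE DEMAND SCHEDULES

For trader $i$ and round $s$, define the random vector

$$g_{i,s}=\lambda_s(H)\;U_i'\Big(\omega,\ w_i(x_i,H_s)\cdot\big(f-c(H_s)\big)\Big)\;\big(f-c(H_s)\big).\tag{6}$$

It is the gradient of her utility with respect to her position, weighted by the chance that the lottery selects round $s$. For $h$ of length $s-1$, put

$$G_i(x,h)=E_i\big[g_{i,s}\,\mathbf 1\{x_i=x,\ H_s=h\}\big].$$

**Theorem 3** *There are demand schedules such that, for all $i$, $x$, and $h$,*

$$G_i(x,h)\cdot\big(v-w_i(x,h)\big)\le0\qquad\text{for all }v\in Q.\tag{7}$$

**Proof.** The profiles of schedules form a finite product of copies of $Q$. The probability of rounding a number $z$ to $k\gamma$ is $\max(0,1-|z-k\gamma|/\gamma)$, which is continuous in $z$. Hence the probability of each history in each state is continuous in the profile. The functions $c$ and $\lambda_s$ do not depend on the profile, and $U_i'$ is continuous. So every $G_i(x,h)$ is continuous in the profile.

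Consider the map that replaces each $w_i(x,h)$ by the point of $Q$ nearest to $w_i(x,h)+G_i(x,h)$. By Brouwer's theorem it has a fixed point. At a fixed point, the characterization of nearest points in a convex set is exactly (7). □

Pairing a fixed-point or minimax argument with a forecast that no bettor can exploit is familiar from the theory of calibration (Kakade and Foster 2008; Foster and Hart 2021).

### 5.3 STAGE TWO: A TRADING SESSION

Fix the schedules of Theorem 3. A *session* has four steps.

1. The auctioneer draws $t$ uniformly from $\{1,\ldots,L\}$ and announces it.

2. It runs rounds $1,\ldots,t-1$ of the search, announcing each $Z_s$. Everyone now knows $H_t$.

3. It runs rounds $t,\ldots,L$ without announcements. It writes each $Z_s$ as a binary word of fixed length, and passes the bits through the masking procedure with each trader separately, using independent coins. Trader $i$ applies Theorem 2 to the vector $g_{i,t}$, under her distribution for the search conditional on $x_i$ and $H_t$. At the start of each round she reports her demand for every history on her list. The auctioneer uses the demand for the true history.

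4. With probability $\lambda_t(H)$, the auctioneer announces that the market *closes*, at prices $p=c(H_t)$ and positions $w_i=w_i(x_i,H_t)$. Otherwise it announces that the session has failed.

**Theorem 4** *A session has the following properties.*

*(a) In every state, it closes with probability exactly $1/L$.*

*(b) For every state $\omega$ and every $y\in K$, $\ E\big[\mathbf 1\{\text{close}\}\sum_i w_i\cdot(y-p)\mid\omega\big]\le\varepsilon/(2L)$.*

*(c) Whenever it closes, each $w_i$ maximizes trader $i$'s expected utility at prices $p$, conditional on her entire view.*

**Proof.** By Theorem 2(a), the auctioneer always has the demands for the true history. So given $\omega$, the history $H$ has the same distribution as in Section 5.1, and it is unaffected by $t$ and by the coins used for masking. The closing probability is therefore $\frac1L E[\sum_t\lambda_t(H)\mid\omega]=1/L$, which is (a). The expectation in (b) is $1/L$ times the expectation of the left side of (5), which proves (b).

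For (c), fix a view $V$ of trader $i$ just before step 4, after which closing has positive probability. It consists of $t$, her signal $x$, the partial history $h=H_t$, and her labels. Given $\omega$, $H$, and $V$, the session closes with probability $\lambda_t(H)$. So after closing, her expected utility from a position $v$ is a positive multiple of

$$F(v)=E_i\Big[\lambda_t(H)\,U_i\big(\omega,\ v\cdot(f-c(h))\big)\ \Big|\ V\Big].$$

The function $F$ is concave. By (6) and Theorem 2(b), its gradient at $w_i(x,h)$ is

$$E_i[g_{i,t}\mid V]=E_i[g_{i,t}\mid x_i=x,\ H_t=h]=\frac{G_i(x,h)}{P_i(x_i=x,\ H_t=h)}.$$

By (7) and concavity, $w_i(x,h)$ maximizes $F$ over $Q$. □

### 5.4 STAGE THREE: REPETITION AND ROUNDING

**Theorem 5** *Every economy of Section 3 has a mechanism with Properties 1, 2, and 3. The auctioneer's rule depends only on $n$, $d$, $\varepsilon$, and $K$.*

**Proof.** *Repetition.* A failed session leaves the traders in a new economy of the same kind. Its states are the pairs of positive probability consisting of $\omega$ and a record of the auctioneer's random choices that ends in failure. Its signals are the traders' views. Its priors are their distributions over these pairs, conditional on failure. The new priors have full support, because the distribution of the record given $\omega$ is common to all traders.

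We may therefore apply Theorem 3 again and hold another session. The parameters $L$ and $\gamma$ do not depend on the state space, so they stay the same.

Hold sessions until one closes, up to a limit of $T=\lceil L\ln(2nd/\varepsilon)\rceil$. If none closes, the price is the centroid of $K$ and all positions are zero. By Theorem 4(a), session $k$ is reached with probability $(1-1/L)^{k-1}$ in every state.

By Theorem 4(c), runs that close contribute at most zero to (1), whatever the map $v$. On the remaining runs the integrand is at most $d$. Hence

$$\sum_i r_i\le nd\,(1-1/L)^T\le\varepsilon/2.$$

By Theorem 4(b), the expectation in Property 2 is at most

$$\sum_{k\ge1}(1-1/L)^{k-1}\frac{\varepsilon}{2L}=\varepsilon/2.$$

*Counting.* We have $L=O(dB)$ and $T=O(dB^2)$. Each $Z_s$ has $O(dB)$ bits, so a history has $M=O(d^2B^2)$ bits. In a session, a trader sends at most $M$ tables of $O(d^2)$ numbers each, and at most $L(d+1)$ demand vectors. She receives $O(M)$ bits and labels. Over all sessions she exchanges $O(TMd^2)=O(d^5B^4)$ numbers.

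*Rounding.* Let $\rho$ be a negative power of two. Traders use the same maps from views to messages as before, but round demands and table probabilities to multiples of $\rho$, keeping each row a probability distribution. The auctioneer rounds $\lambda_t$ likewise. At views that were impossible before, traders send fixed default messages.

Fix $\omega$, and couple the exact and rounded mechanisms. While the auctioneer's random choices agree, so do all views. The distributions of its next choice then differ in total variation by at most

- $n\rho/\gamma$ for a coordinate of some $Z_s$;
- $(2d+2)\rho$ for a label;
- $\rho$ for the closing decision.

The choice of $t$ is the same in both. There are at most $T(Ld+nM+2)=2^{O(B)}$ choices in all, and $n/\gamma=2^{O(B)}$. So we can choose $\rho=2^{-O(B)}$, with $\rho\le\varepsilon/(4nd)$, such that the two runs differ with probability at most $\xi=\varepsilon/(16nd)$.

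When the runs agree, prices are equal and positions differ by at most $\rho$ in each coordinate. The integrand of (1) is bounded by $2d$ in absolute value. Thus for every map $v$, the expectation in (1) changes by at most $4d\xi+d\rho$, and the total regret grows by at most $4nd\xi+nd\rho\le\varepsilon/2$. Similarly, the expectation in Property 2 changes by at most $2nd\xi+nd\rho\le\varepsilon/2$. This proves Properties 1 and 2.

Every number now has $O(B)$ bits, which proves Property 3. The final prices need not be transmitted, since they are a function of the announcements. □

### 5.5 CONSENSUS, WITH AND WITHOUT AN AUCTIONEER

Suppose now that the agents share a prior, and let $a_i=E[f\mid V_i]$ be the final belief of agent $i$. The next result is a quantitative no-trade argument, in the spirit of Milgrom and Stokey (1982).

**Theorem 6** *Under a common prior, the mechanism of Theorem 5 for the utilities $U_i(\omega,m)=m$ satisfies*

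$$\sum_{i=1}^n E\,\|a_i-p\|_1\le2\varepsilon.\tag{8}$$

**Proof.** For these utilities, $\max_v E[v(V_i)\cdot(f-p)]=E\|a_i-p\|_1$. So the left side of (8) equals

$$\sum_i r_i+E\Big[\sum_i w_i\cdot(f-p)\Big].$$

Apply Property 1, and Property 2 with $y=f(\omega)$. □

Run the mechanism with $\varepsilon\delta/2$ in place of $\varepsilon$, and apply Markov's inequality. With probability at least $1-\delta$, all pairs of agents then agree on all $d$ expectations to within $\varepsilon$. The cost per agent is $O(d^5\log^5(2nd/(\varepsilon\delta)))$ bits.

Polynomial dependence on $d\log(1/\varepsilon)$ is necessary, by the counting argument of Aaronson (2005). Let $f$ be uniform on a grid with at least $1/\varepsilon$ evenly spaced values per coordinate. Let agent 1 know $f$ and agent 2 know nothing. If agent 2 receives $C$ bits, her belief has at most $2^C$ possible values. Each is within $\varepsilon$, in every coordinate, of at most a fraction $(3\varepsilon)^d$ of the grid. Agreement with probability $1/2$ therefore requires $C\ge d\log_2(1/(3\varepsilon))-1$.

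**Theorem 7** *Let $n\ge3$ and $K=[0,1]^d$. Properties 1 and 2, and hence (8), can be achieved with no auctioneer, by traders who have private coins and pairwise private channels. The total communication is polynomial in $n$, $d$, and $\log(1/\varepsilon)$.*

**Proof.** We first make the auctioneer computationally efficient, using the central-cut ellipsoid method (Grötschel, Lovász, and Schrijver 1988, Theorem 3.2.1). This method takes a rational volume bound and a separation oracle for a closed convex subset of a given ball. If the oracle never accepts a point, the method halts in oracle-polynomial time with an ellipsoid that contains the set and meets the volume bound.

Answer a query outside the cube with a violated facet. Treat a query inside the cube as the next trial price $c_s$, and answer it with the inequality $Z_s\cdot(y-c_s)\ge0$. If $Z_s=0$, stop and give that round all the weight.

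All answers are valid for the set of points of the cube that satisfy every inequality returned. So after polynomially many rounds in $d$ and $B$, this set has volume less than $(\eta/(nd))^d$. The rest of the proof of Theorem 1 applies, and the weights can be found by linear programming. Pad with rounds of weight zero to a fixed power of two $L$. Theorems 3–6 then hold as before, with a larger polynomial in Property 3. Each step of the auctioneer is now a randomized Boolean circuit of size polynomial in $n$, $d$, and $B$.

We next use the theorem of Ben-Or, Goldwasser, and Wigderson (1988). It lets $n\ge3$ parties who follow a protocol evaluate a randomized circuit with private inputs and outputs, using communication polynomial in $n$ and the circuit size. Conditional on all inputs and outputs, the distribution of what any one party sees, her coins included, depends only on her own input and output.

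Evaluate each step of the auctioneer in this way. Between steps, store its memory as the exclusive-or of two strings, freshly randomized each time and held by traders 1 and 2. Either trader's sequence of strings is uniform and independent of the state and of the simulated run. Thus, given her view in the simulated mechanism, everything else a trader sees is independent of $\omega$. Her posterior and her regret are unchanged, as is the distribution of prices and positions in each state. □

## 6 AN EXAMPLE: A BAYESIAN NETWORK

Take any Bayesian network on binary variables $z$. Following Pennock and Wellman, introduce a security for each joint value of each *family*, that is, each node together with its parents. Their four-node example has $d=18$ such securities. We do not require the network to be moral.

Suppose the traders share the network as a prior and observe signals that are independent given $z$. Suppose also that each trader's likelihood is a product of positive factors on families. This holds, for instance, if she reads independent noisy sensors attached to nodes. Then

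$$\Pr(x_i\mid z)=\exp\big(u_i(x_i)\cdot f(z)\big)$$

for some vectors $u_i(x_i)$. Let $\Lambda$ bound their entries in absolute value. Let $q=E[f\mid x_1,\ldots,x_n]$ be the vector of posterior probabilities given the pooled evidence.

**Theorem 8** *In this economy, the prices of Theorem 6 satisfy $E\|p-q\|_2^2\le(d\Lambda+2)\varepsilon$.*

**Proof.** Put $\theta=\sum_i u_i(x_i)$ and $A(\theta)=\ln\sum_z\Pr(z)e^{\theta\cdot f(z)}$. Bayes' rule gives $q=\nabla A(\theta)$. The Hessian of $A$ is the covariance matrix of a vector in $\{0,1\}^d$, so its eigenvalues lie in $[0,d/4]$.

If $q'=\nabla A(\theta')$, then $q-q'=J(\theta-\theta')$, where $J$ is an average of Hessians. Since $J^2\preceq(d/4)J$,

$$\|q-q'\|_2^2\le\tfrac d4\,(q-q')\cdot(\theta-\theta').\tag{9}$$

The views depend on the state only through the signals. So for any function $v_i$ of $V_i$,

$$E[(q-p)\cdot v_i]=E[(f-p)\cdot v_i]=E[(a_i-p)\cdot v_i].$$

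Take $v_i=u_i(x_i)-E[u_i(x_i)\mid p]$, whose entries are at most $2\Lambda$ in absolute value. Summing over $i$ and using (8),

$$E\big[(q-p)\cdot(\theta-E[\theta\mid p])\big]\le4\Lambda\varepsilon.$$

Let $(q',\theta')$ be a copy of $(q,\theta)$ that is independent of it given $p$. The left side above equals $\frac12E[(q-q')\cdot(\theta-\theta')]$. By (9),

$$E\|q-E[q\mid p]\|_2^2=\tfrac12E\|q-q'\|_2^2\le d\Lambda\varepsilon.$$

Finally, $E[q\mid p]=E[a_1\mid p]$, and all coordinates lie in $[0,1]$. So $E\|E[q\mid p]-p\|_2^2\le E\|a_1-p\|_1\le2\varepsilon$. The two squared errors add to $E\|p-q\|_2^2$. □

The market therefore performs Bayesian inference on the pooled evidence, at a cost polynomial in the number of digits required. In this special case the traders could also have added up their log-likelihoods directly. The point is that the general mechanism, whose auctioneer knows nothing of the factorization, arrives at the same answer.

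## 7 DISCUSSION

We have shown that a market can bring privately informed Bayesian traders to rational expectations, and under a common prior to consensus, with communication per trader polynomial in the number of securities and the number of digits of accuracy. The bound holds however complicated their information is, and although they remember every message. The reason is that only $d$ expectations per trader have to be protected from the search, and a list of $d+1$ candidates suffices to protect them.

The result has several limits.

- It bounds communication, not computation. The traders' schedules come from a fixed-point theorem, and their tables require exact posteriors.
- The traders are price takers who follow the protocol. We make no claim about strategic misreporting.
- Balance holds on average over the auctioneer's lottery, which is weaker than clearing on every run. For risk-neutral traders with a common prior this gap disappears, since by (8) not trading at all has total regret at most $2\varepsilon$.

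Two questions seem most worth pursuing. The first is the right exponent, between $d\log(1/\varepsilon)$ and its fifth power. The second concerns two agents who talk only to each other. Our construction needs a party who keeps a secret from both, although by Theorem 7 an uninformed third agent is enough. We do not know whether two agents alone can always agree with communication polylogarithmic in $1/\varepsilon$.
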